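\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setup}[theorem]{Set-up}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\IC}{\mathbb{C}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IV}{\mathbb{V}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sU}{\mathcal{U}}
\newcommand{\sV}{\mathcal{V}}
\newcommand{\sZ}{\mathcal{Z}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\rH}{\mathrm{H}}
\DeclareMathOperator{\NS}{NS}
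\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ext}{Ext}

\title[The Tate conjecture and constant periods]{The Tate conjecture for surfaces of geometric genus one whose periods need not vary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that in all sufficiently large characteristics the Tate conjecture holds for every minimal surface with $p_g=1$ and $K^2\le 4\chi(\sO)+1$. Nothing is assumed about liftings, moduli or periods. For larger $K^2$, we reduce the conjecture in these characteristics to the reductions of finitely many rigid surfaces.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Statements of main results}
The purpose of this paper is to replace the hypotheses on moduli in the known cases of the Tate conjecture for surfaces of geometric genus one by an inequality between Chern numbers.

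For K3 surfaces the conjecture is a theorem; see \cite{ASD,NO,Maulik,Charles,MPTate} for odd characteristic. Moonen \cite{Moonen} treated varieties with $h^{2,0}=1$ in characteristic $0$, provided that they lie in a family with non-constant period map. Hamacher, Yang and Zhao \cite{HYZ} proved the conjecture for the reductions of such a family modulo all large primes. Guo and Yang \cite[Thm.~1.3]{GY} allowed the surfaces in the family to acquire rational double points. They ask that the Kodaira--Spencer map have rank at least $2$, and they replace the size of $p$ by explicit conditions on the discriminant and on Hodge numbers.

All of these theorems start from a family whose periods vary. Such a family is usually found from an explicit construction of the surfaces, as in \cite[Thm.~9.4]{Moonen}. However, surfaces of general type with $p_g=1$ are far from being classified, and they can move without changing their periods \cite{Todorov}. Our first theorem involves no family.

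\begin{theorem}\label{thm:main}
There is an integer $p_0$ with the following property. Let $X$ be a minimal smooth projective surface over a finitely generated field of characteristic $p\ge p_0$. If
\[
p_g(X)=1\qquad\text{and}\qquad K_X^2\le 4\chi(\sO_X)+1,
\]
then $X$ satisfies the Tate conjecture.
\end{theorem}

A complex minimal surface of general type with $p_g=1$ has either $q=0$ and $K^2\le18$, or $q=1$ and $K^2\le9$. Our inequality reads $K^2\le9$ in the first case and $K^2\le5$ in the second. This is exactly the range in which the expected number of moduli, $10\chi-2K^2+q$, is positive.

Outside this range there are rigid surfaces, such as the Cartwright--Steger surface \cite{CS}. Here a complex surface of general type is called \emph{rigid} if its canonical model is an isolated point of the moduli space. Since $K^2$ is bounded, there are only finitely many rigid minimal surfaces $S_1,\dots,S_r$ with $p_g=1$. We fix smooth projective models of them over $\sO_F[1/N]$, for a number field $F\subset\IC$ and an integer $N$. They turn out to be the only obstacle.

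\begin{theorem}\label{thm:rigid}
There is an integer $p_0$ such that for every prime $p\ge p_0$ the following are equivalent.
\begin{enumerate}[label=\upshape{(\roman*)}]
\item The Tate conjecture holds for all smooth projective surfaces with $p_g=1$ over all finitely generated fields of characteristic $p$.
\item It holds for the reductions of $S_1,\dots,S_r$ at the primes of $F$ above $p$.
\end{enumerate}
\end{theorem}

Both theorems are contained in Theorem~\ref{thm:general}. They rest on a result about complex surfaces, which we state loosely here.

\begin{theorem}[Theorem~\ref{thm:chain}]\label{thm:introchain}
Every complex surface with $p_g=1$ can be joined, by finitely many deformations and degenerations with constant periods, to a surface which is not of general type, or is rigid, or occurs in a family with non-constant periods. If $K^2\le4\chi+1$, the rigid alternative can be avoided.
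\end{theorem}

\begin{remark}[What is not proved]
One would like to have the conjecture for all surfaces with $p_g=1$ in all characteristics. We fall short of this in two ways. First, we do not prove statement (ii) of Theorem~\ref{thm:rigid}. Second, $p_0$ comes from spreading out, and we have no bound for it. In particular, we do not recover the explicit primes obtained in \cite{HYZ,GY} for the families considered there.
\end{remark}

\subsection{Ideas of proof}
If $K^2\le4\chi+1$, then the surface has nontrivial deformations. When the periods vary along them, the Kuga--Satake method applies. Our task is to make use of a deformation along which they do not.

\textbf{Constant periods force a degeneration.} Complete a one-parameter deformation to a family of stable surfaces. If the periods are constant, the Hodge bundle has degree $0$. By Bogomolov's inequality this is impossible when all fibers are Gorenstein (Proposition~\ref{prop:slope}). On a non-Gorenstein fiber, the holomorphic $2$-form survives on one component, and that component has smaller volume. This sets up an induction.

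\textbf{Jumps of the irregularity.} The new component may be irregular even if the general fiber is regular, and it may then violate $K^2\le4\chi+1$. We show that in this case it contains an elliptic curve of small degree (Lemma~\ref{lem:elliptic}). Contracting the curve restores $\chi=2$. The resulting singular surface again has deformations, so the induction continues.

\textbf{Transporting divisors.} We do not know that the surfaces in such a chain are related by algebraic correspondences. Instead, we carry divisors along the reductions of the families, by the flat cohomology argument behind the variational Tate theorems of de Jong and Morrow \cite{Morrow} and Lazda--P\'al \cite{LP}. At the end of the chain we use the method of \cite{MPTate,HYZ}, adapted to a component of a singular fiber.

\subsection{Notations and conventions}
Surfaces are smooth, projective and geometrically connected, unless they are called stable or canonical. A \emph{canonical surface} is the canonical model of a surface of general type. The volume $\vol(X)$ is $K^2$ of the minimal model if $X$ is of general type, and $0$ otherwise. For a complex surface $X$, let $T(X)\subset\rH^2(X,\IQ(1))$ be the orthogonal complement of $\NS(X)$. If $p_g=1$, this is an irreducible Hodge structure.

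Let $X$ be a surface over a finitely generated field $\kappa$, and let $\ell$ be a prime invertible in $\kappa$. An element of $\rH^2(X_{\bar\kappa},\IQ_\ell(1))$ is a \emph{Tate class} if an open subgroup of the Galois group fixes it. It is \emph{algebraic} if it lies in $\NS(X_{\bar\kappa})\otimes\IQ_\ell$. The \emph{defect} $\delta_\ell(X)$ is the codimension of the algebraic classes in the Tate classes. It is a birational invariant, and finitely generated extensions of $\kappa$ do not change it. By the Tate conjecture we mean that $\delta_\ell(X)=0$ for all $\ell$.

\section{Geometric preparations}
In this section everything is over $\IC$. We study how surfaces with $p_g=1$ degenerate when their periods are constant.

\subsection{Semistable families}
By a \emph{semistable family} we mean a morphism $f:Y\to C$ from a smooth projective threefold to a smooth projective curve, whose fibers are connected reduced divisors with simple normal crossings, and whose smooth fibers have $p_g=1$. It has \emph{constant periods} if the lines $\rH^{2,0}(Y_t)$ form a flat subbundle. In that case the monodromy on $\rH^2$ is finite, because it preserves a lattice and the Hodge metric.

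A component of a fiber is \emph{principal} if it has $p_g>0$. Such a component is not ruled, so its birational class is unaffected by a base change or a change of semistable model.

\begin{lemma}\label{lem:CS}
Let $V=\bigcup V_i$ be a fiber of a semistable family, with double curves $V_{ij}$ and dual complex $\Delta$.
\begin{enumerate}[label=\upshape{(\alph*)}]
\item We have $\sum p_g(V_i)\le1$, with equality if and only if the local monodromy on $\rH^2$ is trivial. In particular, if the periods are constant, every fiber has a unique principal component.
\end{enumerate}
Suppose that $V$ has a principal component $X$.
\begin{enumerate}[label=\upshape{(\alph*)},start=2]
\item The map $\bigoplus\rH^1(V_i,\IQ)\to\bigoplus\rH^1(V_{ij},\IQ)$ is surjective, and $\rH^2(\Delta,\IQ)=0$.
\item The specialization map $\rH^2(V,\IQ(1))\to\rH^2_{\lim}(1)$ is surjective. The map $\rH^2(V,\IQ(1))\to T(X)$, given by restriction and orthogonal projection, is surjective and factors through it.
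\end{enumerate}
\end{lemma}

\begin{proof}
These are consequences of the Clemens--Schmid sequence; see \cite{Morrison}. The specialization map is an isomorphism on $\mathrm{gr}_F^0\rH^2$, which has dimension $1$. By the weight spectral sequence of $V$, we get
\[
1=\sum p_g(V_i)+\tfrac12\dim\mathrm{coker}\Big(\bigoplus\rH^1(V_i)\to\bigoplus\rH^1(V_{ij})\Big)+\dim\rH^2(\Delta).
\]
The last two terms vanish exactly when $\rH^2_{\lim}$ is pure, that is, when the unipotent local monodromy is trivial. This gives (a) and (b).

In (c), specialization is surjective by the local invariant cycle theorem. Its kernel is spanned by the classes of the components, so it has type $(0,0)$ and maps to zero in $T(X)$. The map to $T(X)$ is nonzero, since $\rH^2(V,\sO)\to\rH^2(X,\sO)$ is surjective. It is therefore surjective.
\end{proof}

\begin{definition}
Let $X$ and $X'$ be surfaces with $p_g=1$.
\begin{itemize}
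\item $X$ and $X'$ are \textbf{linked} if they are birational to principal components of two fibers of a semistable family with constant periods.
\item $X$ is \textbf{moving} if it is birational to a principal component of a fiber of a semistable family whose periods are not constant.
\item $X$ is \textbf{accessible} if a finite chain of links joins it to a surface which is moving or is not of general type.
\end{itemize}
\end{definition}

\subsection{Stable families with constant periods}
A \emph{stable surface} is a connected projective surface with semi-log-canonical singularities and ample canonical class. We use the following facts on stable families $f:\sZ\to C$ over smooth projective curves; see \cite{KollarBook}, and \cite{Fujino,PX} for (S3). We write $K_f$ for $K_{\sZ/C}$.
\begin{enumerate}[label=(S\arabic*)]
\item A stable family over an open subset of $C$ extends over $C$ after a finite base change.
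\item The numbers $h^i(Z_c,\sO)$ do not depend on $c$.
\item $K_f$ is nef, and $K_f^3>0$ unless $f$ is isotrivial.
\item If the general fiber is a canonical surface, then $\sZ$ has canonical singularities and each pair $(\sZ,Z_c)$ is log canonical.
\end{enumerate}

Suppose that the general fiber has only rational double points and simple elliptic singularities, and that its resolution has $p_g=1$. After a finite base change, $\sZ$ is resolved by a semistable family $Y\to C$. By the periods of $f$ we mean those of $Y$.

\begin{lemma}\label{lem:survive}
In this situation, a component $X$ of $Y_c$ which is of general type is birational to a component of $Z_c$.
\end{lemma}

\begin{proof}
Let $\sE\subset Y$ be the divisor swept out by the elliptic curves over the simple elliptic points of the general fiber. We may assume that $\sE+Y_c$ has simple normal crossings for all $c$. Then $\sZ$ is the log canonical model of $(Y,\sE)$ over $C$ \cite[Ch.~7]{KM}. The minimal model program contracts only uniruled divisors, so $X$ survives on a minimal model. There, by adjunction, the log canonical class restricts on the transform of $X$ to its canonical class plus an effective divisor. This is big, so the map to $\sZ$ does not contract $X$ either.
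\end{proof}

The next inequality is in the spirit of those of Ohno \cite{Ohno} for threefolds fibered over a curve.

\begin{proposition}\label{prop:slope}
Let $f:\sZ\to C$ be a stable family whose general fiber is a canonical surface. If all fibers are Gorenstein, then $K_f^3\le96\deg f_*\omega_f$.
\end{proposition}

\begin{proof}
A finite base change multiplies both sides by its degree. So we may assume that $\sZ$ has a resolution with reduced normal crossing fibers. Then $R^if_*\omega_f$ is the canonical extension of the Hodge bundle $F^2\rH^{2+i}$, and it has nonnegative degree \cite{KollarII}.

The threefold $\sZ$ is Gorenstein and canonical. Choose a projective resolution $\pi:Y\to\sZ$ which is crepant outside a finite set $\Sigma\subset\sZ$ \cite[Thm.~6.23]{KM}. Put $g=f\pi$ and $A=\pi^*K_f$, and set
\[
\kappa=A^3,\qquad \gamma=A\cdot c_2(\Omega_{Y/C}).
\]
The divisor $K_{Y/C}-A$ lies over $\Sigma$, so $A^2K_{Y/C}=AK_{Y/C}^2=\kappa$.

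\emph{Step 1: $\gamma\le24\deg f_*\omega_f$.} Let $d(m)$ be the degree of the determinant of $Rg_*\sO(mA)=Rf_*\omega_f^{m}$. By Grothendieck--Riemann--Roch,
\[
d(m)=\frac{m^3}{6}\kappa-\frac{m^2}{4}\kappa+\frac{m}{12}(\kappa+\gamma)+d(0).
\]
Duality for $f$ gives $d(0)=-d(1)$. Hence $\gamma=24\,d(1)=24(\deg f_*\omega_f-\deg R^1f_*\omega_f)$, and the claim follows.

\emph{Step 2: $\kappa\le4\gamma$.} Let $\Phi$ be the class of a fiber and let $a>0$ be rational. By (S3), $K_f+a\Phi$ is ample. For $m$ large and divisible, let $S\subset Y$ be the preimage of a general member of $|m(K_f+a\Phi)|$. This is a smooth surface, disjoint from $\pi^{-1}(\Sigma)$.

A crepant divisor of multiplicity $\mu$ in $Y_c$ has discrepancy $-\mu$ for the pair $(\sZ,Z_c)$, so $\mu=1$ by (S4). Thus the fibers of $g$ are reduced outside $\pi^{-1}(\Sigma)$, and $g^*\Omega_C|_S\to\Omega_Y|_S$ vanishes at only finitely many points. Its cokernel $\sF=\Omega_{Y/C}|_S$ is therefore torsion free of rank $2$.

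A general fiber $S_t$ of $S\to C$ is a general $m$-canonical curve on $Z_t$. The cotangent bundle of a minimal surface of general type is semistable with respect to the canonical class \cite{Enoki}. By the restriction theorem \cite{Flenner}, $\sF|_{S_t}$ is semistable.

Suppose that $4c_2(\sF)<c_1(\sF)^2$. Bogomolov's theorem \cite{Bogomolov} gives a line bundle $L\subset\sF^{\vee\vee}$ such that $2L-c_1(\sF)$ lies in the positive cone of $S$. By the Hodge index theorem this class has positive degree on $S_t$, which contradicts semistability. Hence
\[
\big(4c_2(\Omega_{Y/C})-K_{Y/C}^2\big)\cdot(A+a\Phi)\ge0 .
\]
Letting $a\to0$ gives $\kappa\le4\gamma$.
\end{proof}

\begin{corollary}\label{cor:nonGor}
Let $f:\sZ\to C$ be a non-isotrivial stable family whose general fiber is a canonical surface with $p_g=1$. If the periods are constant, then some fiber is not Gorenstein.
\end{corollary}

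\begin{proof}
After a base change, $f_*\omega_f$ is the canonical extension of a flat line bundle with trivial monodromy, so it has degree $0$. But $K_f^3>0$ by (S3).
\end{proof}

\subsection{Components of stable surfaces}

\begin{setup}\label{setup}
Let $Z$ be a stable surface with a component birational to a minimal surface $X$ of general type. Let $\bar X$ be the normalization of this component, and let $\bar D\subset\bar X$ be the conductor. Let $\mu:\tilde X\to\bar X$ be the minimal resolution and $\sigma:\tilde X\to X$ the contraction. Write the pullback of $K_Z$ to $\tilde X$ as
\[
M=K_{\tilde X}+\Gamma=P+Q+\Gamma,\qquad P=\sigma^*K_X .
\]
The divisor $Q$ is effective, and it contains a $(-1)$-curve unless it is zero. The $\IQ$-divisor $\Gamma$ has coefficients in $[0,1]$, and it contains the strict transform of $\bar D$. The class $M$ is nef, and it has degree $0$ exactly on the $\mu$-exceptional curves. Finally $M^2\le K_Z^2$, with equality only if $Z$ is irreducible.
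\end{setup}

We use the following observation twice. Suppose that $M=M'+D$, where $M'$ is nef and big and $D$ is effective. Then
\begin{equation}\label{eq:compare}
M^2\ge M'^2,\quad\text{with equality only if }D=0.
\end{equation}
Indeed, $M^2-M'^2=MD+M'D$. If this vanishes, then $M'D=D^2=0$, and $D=0$ by the Hodge index theorem.

\begin{lemma}\label{lem:drop}
If $Z$ is not Gorenstein, then $K_X^2<K_Z^2$.
\end{lemma}

\begin{proof}
Apply \eqref{eq:compare} with $M'=P$. If $K_X^2=K_Z^2$, then $Z$ is irreducible and $\Gamma=0$. So $Z$ is normal with rational double points.
\end{proof}

When $q(X)=1$, we call a curve \emph{horizontal} if the Albanese map does not contract it.

\begin{lemma}\label{lem:elliptic}
In Set-up~\ref{setup}, suppose that $\rH^1(Z,\sO)=0$, $q(X)=1$ and $K_X^2\ge6$. Put $n=K_Z^2$. Suppose that $n\le8$, or that $n=9$ and $Z$ is not Gorenstein. Then $X$ contains a smooth horizontal elliptic curve $E$ with
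\[
K_X^2+K_XE\le n .
\]
The inequality is strict if $Z$ is not Gorenstein.
\end{lemma}

\begin{proof}
\emph{Step 1: $\Gamma$ has a horizontal component $\tilde E$ with coefficient $1$.} Let $B$ be a $\mu$-exceptional curve of positive genus, with coefficient $b$ in $\Gamma$. Then
\[
0=MB\ge(K_{\tilde X}+B)B+(b-1)B^2\ge(b-1)B^2,
\]
so $b=1$. Hence, if the claim fails, the Albanese map descends to $\bar X$ and is locally constant on $\bar D$. Pulling back an antiholomorphic $1$-form, we get a class in $\rH^1(\bar X,\IC)$ which vanishes on $\bar D$. It comes from $\rH^1_c(\bar X\smallsetminus\bar D,\IC)$. As $\bar X\smallsetminus\bar D$ is an open subset of $Z$, it also comes from $\rH^1(Z,\IC)$. Its image in $\rH^1(\tilde X,\sO)$ is nonzero, contrary to $\rH^1(Z,\sO)=0$.

\emph{Step 2: a comparison.} Suppose that $\tau:\tilde X\to X'$ is a birational morphism to a smooth surface, that $E'=\tau(\tilde E)$ is a smooth elliptic curve, and that $K_{X'}+E'$ is nef. We claim that
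\begin{equation}\label{eq:log}
(K_{X'}+E')^2\le n,\quad\text{with equality only if $Z$ is Gorenstein.}
\end{equation}
Put $M'=\tau^*(K_{X'}+E')$. Since $E'$ is smooth, both terms in
\[
M-M'=(K_{\tilde X}+\tilde E-M')+(\Gamma-\tilde E)
\]
are effective. So \eqref{eq:compare} gives the inequality. In case of equality, $Z$ is irreducible, $\Gamma=\tilde E$ and $M\tilde E=0$. Then $Z$ is normal, with one simple elliptic point and otherwise rational double points. Hence it is Gorenstein.

\emph{Step 3: $E=\sigma(\tilde E)$ is a smooth elliptic curve.} Being horizontal, $E$ is not rational. So $e=K_XE\ge1$, and it is enough to show that $p_a(E)\le1$. We have
\begin{equation}\label{eq:budget}
9\ge n\ge M^2=K_X^2+P\Gamma+M(Q+\Gamma)\ge 6+e+MQ+M\tilde E,
\end{equation}
and $M\tilde E\ge2p_a(\tilde E)-2$. In particular $e\le3$. If $e=3$, then $MQ=M\tilde E=0$. As $\mu$ contracts no $(-1)$-curve, $Q=0$. So $E=\tilde E$ has arithmetic genus $1$.

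Let $e\le2$. The Hodge index theorem gives $E^2\le e^2/K_X^2<1$. By adjunction, either $p_a(E)\le1$, or $e=2$, $E^2=0$ and $p_a(E)=2$. Suppose the latter. By \eqref{eq:budget} we have $p_a(\tilde E)=1$. So $E$ has a double point, and $\sigma$ factors through the blow-up $X'$ of this point. The strict transform $E'\subset X'$ is a smooth elliptic curve with $E'^2=-4$.

The class $K_{X'}+E'$ is the sum of the pullback of $K_X$, the exceptional curve and $E'$. It has degrees $1$ and $0$ on these two curves, so it is nef. Its square is $K_X^2+3\ge9$. By \eqref{eq:log}, $n=9$ and $Z$ is Gorenstein, which we have excluded.

The lemma now follows from \eqref{eq:log} with $X'=X$, since $(K_X+E)^2=K_X^2+K_XE$.
\end{proof}

\subsection{Existence of deformations}

\begin{lemma}\label{lem:nonrigid}
A minimal surface $X$ of general type with $p_g=1$ and $K_X^2\le4\chi(\sO_X)+1$ is not rigid.
\end{lemma}

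\begin{proof}
The Kuranishi space of $X$ is finite over that of its canonical model \cite{BW}, and the automorphism group is finite. So it suffices to show that the Kuranishi space has positive dimension. Riemann--Roch gives $h^1(T_X)-h^2(T_X)=10\chi-2K_X^2$. This is at least $2$ if $q=0$.

If $q=1$, it is at least $0$. Let $\eta$ and $\omega$ be a nonzero holomorphic $1$-form and $2$-form. On a compact K\"ahler manifold, every obstruction class in $\rH^2(T_X)$ acts as zero on Hodge cohomology by contraction \cite{Manetti}. Hence all obstructions lie in the kernel of $\theta\mapsto\int(\theta\lrcorner\,\eta)\wedge\omega$. This functional is Serre dual to the nonzero section $\eta\otimes\omega$ of $\Omega^1_X\otimes K_X$. So the Kuranishi space is cut out in $\rH^1(T_X)$ by at most $h^2(T_X)-1$ equations.
\end{proof}

Now let $X$ be minimal of general type with $p_g=q=1$. Let $E\subset X$ be a smooth horizontal elliptic curve with $K_XE\le2$. Denote by $Z(X,E)$ the log canonical model of $(X,E)$, obtained by contracting $E$ and the $(-2)$-curves disjoint from it. It is a stable surface with $K^2=K_X^2+K_XE$. Besides rational double points it has one simple elliptic point, which is a hypersurface singularity of type $\tilde E_8$ or $\tilde E_7$. Since $\rH^1(X,\sO)\to\rH^1(E,\sO)$ is bijective, the Leray spectral sequence shows that $Z(X,E)$ has $h^1(\sO)=0$ and $h^2(\sO)=1$.

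\begin{lemma}\label{lem:singdef}
If $K_X^2+K_XE\le9$, then $Z=Z(X,E)$ is a fiber of a non-isotrivial stable family $\sZ\to C$ of one of the following kinds.
\begin{enumerate}[label=\upshape{(\Alph*)}]
\item The general fiber is a canonical surface with $p_g=1$ and $q=0$.
\item The general fiber is $Z(X_t,E_t)$, where the $X_t$ are deformations of $X$ and form a non-isotrivial family.
\end{enumerate}
\end{lemma}

\begin{proof}
As $Z$ is a reduced local complete intersection, its versal deformation space has dimension at least $\dim\Ext^1(\Omega_Z,\sO)-\dim\Ext^2(\Omega_Z,\sO)$. There are no vector fields on $Z$, and the higher Ext groups vanish. So Riemann--Roch for the virtual tangent bundle shows that this number is $10\chi(\sO_Z)-2K_Z^2\ge2$. Since $\omega_Z$ is ample and $\mathrm{Aut}(Z)$ is finite, there is a non-isotrivial algebraic family over a curve through $Z$. We complete it by (S1).

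In the versal deformation of an $\tilde E_7$ or $\tilde E_8$ singularity, all fibers have at worst rational double points, except those along the equisingular line on which only the $j$-invariant varies \cite{Saito}. Along that line a weighted blow-up resolves the singularities simultaneously. Together with (S2), this gives the two cases. In case (B) the $X_t$ are not isotrivial, because a surface of general type contains only countably many elliptic curves.
\end{proof}

\section{Periods and divisors in positive characteristic}
We now show that, after reduction modulo almost all primes, linked surfaces have the same defect and moving surfaces have none.

\subsection{General set-up}
Given finitely many complex varieties and morphisms, we spread them out over a finitely generated subring $R\subset\IC$ which is smooth over $\IZ$. We enlarge $R$ so that smooth projective varieties stay smooth and projective. The same goes for all strata of the normal crossing fibers under discussion. We also ask that the N\'eron--Severi groups of the given surfaces be generated by line bundles defined over $R$.

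A statement holds \emph{for almost all $s$} if, after enlarging $R$, it holds for every point $s\in\Spec R$ of characteristic $p>0$, closed or not, and every $\ell\neq p$. No enlargement below depends on $\ell$. All $\ell$-adic sheaves are taken over $R[1/\ell]$.

Fix such an $s$. Let $k$ be an algebraic closure of its residue field, and put $W=W(k)$. Since $R$ is smooth, $R\to k$ lifts to a map $R\to W$. We make the lift injective by sending \'etale coordinates to algebraically independent elements. We then identify an algebraic closure of $W[1/p]$ with $\IC$, compatibly with $R\subset\IC$.

For a complex surface $X$, let $T_\ell(X_s)\subset\rH^2(X_k,\IQ_\ell(1))$ be the orthogonal complement of the specialization of $\NS(X)$. Then $T_\ell(X_s)\simeq T(X)\otimes\IQ_\ell$, and the defect of $X_s$ can be computed in this subspace.

\begin{lemma}\label{lem:specialize}
Let $O$ be a complete discrete valuation ring with residue field $k$. Let $\sV$ be projective and flat over $O$, with smooth generic fiber, and let its special fiber be a reduced simple normal crossing surface. If $\tau\in\rH^2(\sV,\IQ_\ell(1))$ is algebraic on the geometric generic fiber, then it is algebraic on every component $X$ of the special fiber.
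\end{lemma}

\begin{proof}
After a finite extension of $O$, the line bundles involved are defined on the generic fiber. They extend to the smooth locus $\sU$ of $\sV/O$, which is regular. Subtracting a combination of their classes from $\tau|_\sU$, we get a class which vanishes on $\sU_{\bar\eta}$. Since $\sU$ has no vanishing cycles, the restriction $\rH^2(\sU)\to\rH^2(\sU_k)$ factors through $\rH^2(\sU_{\bar\eta})$. So $\tau|_X$ agrees with an algebraic class on a dense open subset of $X$. The kernel of restriction to that subset is spanned by classes of curves.
\end{proof}

\subsection{Constant periods}
We write $\rH^i(-,\IZ_p(1))$ for the cohomology of $R\varprojlim R\Gamma_{\mathrm{fppf}}(-,\mu_{p^r})$. For a smooth projective variety over $k$, this group is $0$ if $i=0$ and $T_p\Pic$ if $i=1$. For $i=2$, there is a functorial isomorphism
\begin{equation}\label{eq:illusie}
\rH^2(-,\IZ_p(1))\otimes\IQ\simeq\rH^2_{\mathrm{crys}}(-/W)[1/p]^{\varphi=p},
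\end{equation}
compatible with Chern classes \cite[II.5]{Illusie}. The following lemma is a variant of the results of \cite{Morrow,LP}.

\begin{lemma}\label{lem:lift}
Let $\sV$ be projective and flat over $k[\![u]\!]$, and let its special fiber $V=\bigcup V_i$ be a reduced simple normal crossing surface. Assume that $V$ satisfies Lemma~\ref{lem:CS}\textup{(b)} with $\IQ_\ell$-coefficients. Let $\xi_i\in\NS(V_i)_\IQ$ have degree $0$ on all double curves. Suppose that some $\theta\in\rH^2(\sV,\IZ_p(1))\otimes\IQ$ restricts to $c_1(\xi_i)$ on each $V_i$. Then some element of $\Pic(\sV)_\IQ$ restricts to $\xi_i$ on each $V_i$.
\end{lemma}

\begin{proof}
We are free to multiply $\theta$ and the $\xi_i$ by a positive integer. Represent $\xi_i$ by a line bundle $L_i$. By hypothesis, the map of Picard varieties $\prod\Pic^0(V_i)\to\prod\Pic^0(V_{ij})$ is surjective. So we can arrange that the $L_i$ are isomorphic on the double curves. Consider the exact sequence
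\[
1\to\sO_V^\times\to\prod\sO_{V_i}^\times\to\prod\sO_{V_{ij}}^\times\to\prod\sO_{V_{ijl}}^\times\to1 .
\]
It shows that the obstruction to gluing the $L_i$ lies in $\rH^2(\Delta,k^\times)$, a torsion group. After taking a power, they therefore glue to some $L\in\Pic(V)$.

The same sequence shows that the kernel of $\rH^2(V,\IZ_p(1))\to\bigoplus\rH^2(V_i,\IZ_p(1))$ is a subquotient of the cokernel of $\bigoplus T_p\Pic(V_i)\to\bigoplus T_p\Pic(V_{ij})$. This cokernel is finite. So we may assume that $\theta$ is integral and that $\theta|_V=c_1(L)$.

Let $\sV_n$ be the $n$th infinitesimal neighborhood of $V$, and let $I_n$ be the ideal of $V$ in it. The obstruction to extending $L$ to $\sV_n$ lies in $\rH^2(1+I_n)$, which is killed by some $p^r$. Reduce the triangle
\[
R\Gamma(1+I_n)\to R\Gamma(\sV_n,\Gm)\to R\Gamma(V,\Gm)
\]
modulo $p^r$. The class of $L$ in $\rH^2(V,\mu_{p^r})$ extends to $\sV_n$, so the obstruction dies in $\rH^2(R\Gamma(1+I_n)/p^r)$. This group contains $\rH^2(1+I_n)/p^r=\rH^2(1+I_n)$. Hence $L$ extends to every $\sV_n$.

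The extensions to $\sV_n$ form a torsor under the kernel of $\Pic(\sV_n)\to\Pic(V)$. These kernels are the groups of $k$-points of algebraic groups, so they satisfy the Mittag-Leffler condition. Thus there is a compatible system of extensions, and it algebraizes by Grothendieck's existence theorem.
\end{proof}

\begin{proposition}\label{prop:link}
If $X$ and $X'$ are linked, then $\delta_\ell(X_s)=\delta_\ell(X'_s)$ for almost all $s$.
\end{proposition}

\begin{proof}
We may assume that $X\subset Y_c$ and $X'\subset Y_{c'}$ are principal components in a semistable family $Y\to C$ with trivial monodromy on $\rH^2$. For a smooth fiber $Y_t$, the map $\rH^2(Y,\IQ)\to\rH^2(Y_t,\IQ)$ is then surjective, by the global invariant cycle theorem. By Lemma~\ref{lem:CS}(c), the maps
\[
r:\rH^2(Y,\IQ(1))\to T(X),\qquad r':\rH^2(Y,\IQ(1))\to T(X')
\]
are surjective and factor through the irreducible Hodge structure $T(Y_t)$. So they have the same kernel. Their $\ell$-adic versions at $s$ give a Galois equivariant isomorphism $T_\ell(X_s)\simeq T_\ell(X'_s)$. By symmetry, it suffices to show that it sends algebraic classes to algebraic classes.

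Let $X=V_1,V_2,\dots$ be the components of $Y_c$. The image of $\rH^2(Y,\IQ(1))$ in $\bigoplus\rH^2(V_i,\IQ(1))$ is a Hodge substructure which surjects onto $T(X)$. The complement of $T(X)$ in this sum has type $(0,0)$. So the image contains $T(X)\oplus0\oplus\cdots\oplus0$. By the comparison theorems, applied to the lift over $W$, the same holds in the $\ell$-adic and the rational crystalline cohomology of the reductions.

Let $\xi\in\NS(X_k)_\IQ$ be orthogonal to $\NS(X)$. In particular, it has degree $0$ on the double curves. By the previous paragraph, $(\xi,0,\dots,0)$ is the restriction of a class $\tau\in\rH^2(Y_k,\IQ_\ell(1))$. It is also the restriction of a crystalline class $\theta$. Since $F$-isocrystals over $k$ are semisimple, we can take $\varphi(\theta)=p\theta$. We view $\theta$ as a flat cohomology class by \eqref{eq:illusie}.

Let $\sV$ be the base change of $Y_k$ to the complete local ring of $C_k$ at $c$. Lemma~\ref{lem:lift} gives $L\in\Pic(\sV)_\IQ$ which restricts to $(\xi,0,\dots,0)$. By proper base change and Lemma~\ref{lem:CS}(b), an $\ell$-adic class of degree $2$ on $\sV$ is determined by its restrictions to the components. Hence $\tau|_\sV=c_1(L)$. So $\tau$ is algebraic on the geometric generic fiber of $Y_k\to C_k$. By Lemma~\ref{lem:specialize}, applied at $c'$, the class $r'(\tau)$ is algebraic. This class is the image of $\xi=r(\tau)$.
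\end{proof}

\subsection{Non-constant periods}
Let $\mathscr S$ be the integral model of the spinor Shimura variety of a lattice of signature $(n,2)$, with small level, away from $2$ and the primes dividing the discriminant or the level \cite{MPSpin}. It carries the Kuga--Satake abelian scheme $\sA$, and local systems $\bL_\ell$ inside the endomorphisms of its first cohomology. An endomorphism of a pullback of $\sA$ is \emph{special} if its class lies in $\bL_\ell$. We use two results of Madapusi Pera.
\begin{enumerate}[label=(M\arabic*)]
\item At a point of $\mathscr S$ over a finitely generated field of characteristic $p$, the Tate classes in $\bL_\ell$ are spanned by special endomorphisms \cite[Thm.~6.4]{MPTate}.
\item The locus in a complete local ring of $\mathscr S$ to which a special endomorphism deforms is cut out by one equation \cite[Cor.~5.17]{MPSpin}.
\end{enumerate}

For a smooth fiber, the next statement is due to Hamacher, Yang and Zhao \cite{HYZ}, and we follow their argument in Steps 2 and 3. The use of Noether--Lefschetz points in Step 1 is borrowed from \cite[\S3.3]{GY}.

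\begin{proposition}\label{prop:moving}
If $X$ is moving, then $\delta_\ell(X_s)=0$ for almost all $s$.
\end{proposition}

\begin{proof}
We may assume that $X$ is the principal component of the fiber $Y_0$ of a semistable family $f:Y\to C$ with non-constant periods. Remove from $C$ all points other than $0$ with singular fiber. Let $\IV\subset R^2f_*\IQ(1)|_{C\smallsetminus0}$ be the orthogonal complement of the N\'eron--Severi group of a very general fiber. By Lemma~\ref{lem:CS}(a), it extends to a variation of Hodge structure on $C$.

The very general fiber of $\IV$ is irreducible and its periods vary. So, by the theorem of the fixed part, no nonzero vector of $\IV\otimes\IQ_\ell$ has a finite monodromy orbit. After replacing $C$ by a finite \'etale cover, we obtain a period morphism $\rho:C\to\mathscr S_\IC$, with $\rho^*\bL_\ell=\IV\otimes\IQ_\ell$. Orthogonal projection gives a surjection of sheaves on $C$,
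\[
\pi:R^2f_*\IQ_\ell(1)\to\rho^*\bL_\ell .
\]
By Lemma~\ref{lem:CS}(c), the map $r:\rH^2(Y_0,\IQ(1))\to T(X)$ factors through a surjection of Hodge structures $\bar r:\IV_0\to T(X)$. Spread out $f$ and $\rho$ over $R$, so that $C_R$ is the complement of an \'etale divisor in a smooth projective curve.

\emph{Step 1: $\pi$ is defined over $R$.} By Green's density criterion \cite[Prop.~5.20]{Voisin}, there are points $c_i\in C\smallsetminus0$ and Hodge classes $\lambda_i\in\IV_{c_i}$ whose parallel transports form a basis of one fiber of $\IV$. Each $\lambda_i$ is, up to a multiple, the class of a line bundle on $Y_{c_i}$ and of a special endomorphism of $\sA_{c_i}$. Enlarge $R$ so that all of these are defined over it.

For $g\in\mathrm{Aut}(\IC/R)$, the difference $g(\pi)-\pi$ kills every $\lambda_i$, and hence kills $\IV\otimes\IQ_\ell$. It also kills the orthogonal complement of $\IV$. So it is zero, and $\pi$ descends to the fraction field of $R$. It extends over $C_R$, because its target is lisse and $C_R$ is normal. Along the section $0$, all sheaves involved are lisse. So at the point $x=0_s$ we get Galois equivariant surjections
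\[
\rH^2(Y_{0,k},\IQ_\ell(1))\xrightarrow{\ \pi\ }\bL_{\ell,x}\xrightarrow{\ \bar r\ }T_\ell(X_s),
\]
whose composite is $r$. The Galois action on $\bL_{\ell,x}$ is semisimple, by the theorems of Tate and Zarhin for $\sA_x$. So every Tate class of $T_\ell(X_s)$ lifts to a Tate class of $\bL_{\ell,x}$. By (M1), it remains to show that $\bar r(\zeta)$ is algebraic for each special endomorphism $\zeta\ne0$ of $\sA_{x,k}$.

\emph{Step 2: $\zeta$ lifts to characteristic $0$.} The complete local ring of $C_W$ at $x$ is $W[\![u]\!]$. By (M2), the deformation locus of $\zeta$ in it is defined by one element $h$ of the maximal ideal. Suppose that $p$ divides $h$. Then $\zeta$ extends over $k[\![u]\!]$, so it is defined over a finite extension of the function field of $C_k$. Its class therefore has a finite orbit under $\pi_1(C_k)$.

By Abhyankar's lemma, $\rho^*\bL_\ell$ is tamely ramified. So the monodromy of $C_\IC$ acts through the specialization map to the tame fundamental group of $C_k$ \cite[Exp.~XIII]{SGA1}. Thus $\zeta$ has a finite orbit in characteristic $0$ as well, which is impossible. Hence $p\nmid h$. By Weierstrass preparation, $\zeta$ deforms along an $O$-point of $C_W$ through $x$, where $O$ is a discrete valuation ring finite and flat over $W$.

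\emph{Step 3: $\bar r(\zeta)$ is algebraic.} The geometric generic point of $\Spec O$ is a point $c\in C(\IC)$, and $\zeta$ gives a Hodge class in $\IV_c$. If $c=0$, then $\bar r(\zeta)=0$, because $T(X)$ contains no nonzero Hodge class. Otherwise, choose
\[
\tau\in\rH^2(Y_{0,k},\IQ_\ell(1))=\rH^2(Y_O,\IQ_\ell(1))
\]
with $\pi(\tau)=\zeta$. The kernel of $\pi$ at $c$ consists of algebraic classes. So $\tau$ is algebraic on $Y_c$, by the Lefschetz $(1,1)$-theorem. By Lemma~\ref{lem:specialize}, it is algebraic on $X_k$. Hence so is $r(\tau)=\bar r(\zeta)$.
\end{proof}

\section{Proofs of theorems}

\subsection{Chains of links}
We first prove the precise form of Theorem~\ref{thm:introchain}.

\begin{theorem}\label{thm:chain}
Let $X$ be a complex surface with $p_g=1$.
\begin{enumerate}[label=\upshape{(\alph*)}]
\item Either $X$ is accessible, or a chain of links joins it to some $S_i$ with $K_{S_i}^2\le\vol(X)$.
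\item If $\vol(X)\le4\chi(\sO_X)+1$, then $X$ is accessible.
\end{enumerate}
\end{theorem}

\begin{proof}
We may assume that $X$ is minimal of general type. Then $\chi(\sO_X)\ge1$, so $q(X)\le1$.

(a) We use induction on the volume. If $X$ is rigid, there is nothing to prove. Otherwise its canonical model is a fiber of a non-isotrivial stable family, by (S1). If the periods of this family are not constant, $X$ is moving. If they are constant, Corollary~\ref{cor:nonGor} gives a non-Gorenstein fiber $Z_c$. Let $X_1$ be the principal component over $c$ in a semistable model. Then $X$ is linked to $X_1$. Moreover $\vol(X_1)<\vol(X)$, by Lemmas~\ref{lem:survive} and~\ref{lem:drop}.

(b) By Lemma~\ref{lem:nonrigid}, every $S_i$ has $K^2\ge6$. So (a) shows that all surfaces with $p_g=1$ and volume at most $5$ are accessible. This settles the case $q=1$.

For $q=0$ we prove more. Consider minimal surfaces $X$ with $p_g=1$ and $K_X^2\ge6$, together with a stable model $Z$ of one of two types:
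\begin{enumerate}[label=(\Roman*)]
\item $q(X)=0$, $Z$ is the canonical model, and $K_Z^2\le9$;
\item $q(X)=1$, $Z=Z(X,E)$ for a smooth horizontal elliptic curve $E$, and $K_Z^2=K_X^2+K_XE\le8$.
\end{enumerate}
Put $n=K_Z^2$. We show that $X$ is accessible, by induction on the pair $(n,K_X^2)$ in lexicographic order.

By Lemmas~\ref{lem:nonrigid} and~\ref{lem:singdef}, $Z$ is a fiber of a non-isotrivial stable family $\sZ\to C$ of kind (A) or (B). For type (I) the family is of kind (A). If its periods are not constant, $X$ is moving. So assume that they are constant. We choose a point $c\in C$ as follows.
\begin{itemize}
\item For kind (A), choose $c$ such that $Z_c$ is not Gorenstein.
\item For kind (B), complete the canonical models of the $X_t$ to a second stable family over $C$, after a base change. Choose $c$ such that the fiber of this second family is not Gorenstein.
\end{itemize}
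Both choices are possible by Corollary~\ref{cor:nonGor}. Let $X_1$ be the minimal model of the principal component over $c$. Then $X$ is linked to $X_1$, and we may assume that $\vol(X_1)\ge6$. By Lemma~\ref{lem:survive}, $X_1$ is birational to a component of $Z_c$. We have $K_{Z_c}^2=n$, and $\rH^1(Z_c,\sO)=0$ by (S2).

\emph{Kind (A).} If $q(X_1)=0$, then $K_{X_1}^2<n$ by Lemma~\ref{lem:drop}. If $q(X_1)=1$, Lemma~\ref{lem:elliptic} gives a curve $E_1$ with $K_{X_1}^2+K_{X_1}E_1<n\le9$. In both cases $X_1$ has a model of type (I) or (II) with a smaller value of $n$.

\emph{Kind (B).} Here $K_X^2<n\le8$. Lemmas~\ref{lem:survive} and~\ref{lem:drop}, applied to the second family, give $K_{X_1}^2<K_X^2$. If $q(X_1)=0$, then $X_1$ is of type (I) with a smaller value of $n$. If $q(X_1)=1$, then Lemma~\ref{lem:elliptic}, applied to $Z_c$, gives a curve $E_1$ with $K_{X_1}^2+K_{X_1}E_1\le n$. So $X_1$ has a model of type (II), for which $n$ has not increased and the volume has decreased.

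In all cases $X_1$ is accessible by induction, and hence so is $X$.
\end{proof}

\subsection{A general statement}
Theorem~\ref{thm:main} is part (a) of the following theorem. Theorem~\ref{thm:rigid} follows from part (b), since the reductions of the $S_i$ at large primes have $p_g=1$.

\begin{theorem}\label{thm:general}
There is an integer $p_0>N$ with the following property. Let $X$ be a surface with $p_g=1$ over a finitely generated field of characteristic $p\ge p_0$.
\begin{enumerate}[label=\upshape{(\alph*)}]
\item If $\vol(X)\le4\chi(\sO_X)+1$, then $X$ satisfies the Tate conjecture.
\item If $X$ does not satisfy the Tate conjecture, then there are an index $i$ and a prime $\mathfrak p\mid p$ of $F$ such that $K_{S_i}^2\le\vol(X)$ and $\delta_\ell(X)=\delta_\ell(S_{i,\mathfrak p})$ for all $\ell\ne p$.
\end{enumerate}
\end{theorem}

\begin{proof}
We may replace the base field by a finite extension and assume that $X$ is geometrically minimal.

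\emph{Step 1: surfaces not of general type.} We recall why these satisfy the Tate conjecture when $p\ge11$. By the classification of surfaces, $X$ is abelian, K3 or elliptic. The first case is due to Tate and Zarhin, and the second is \cite{MPTate}.

Let $X$ be elliptic over a curve of genus $g$, and let $J$ be its Jacobian surface. A multisection defines a dominant rational map $X\dashrightarrow J$, which induces an isomorphism on $\rH^2$ modulo algebraic classes. The height $h$ of $J$ is $\chi(\sO_J)=\chi(\sO_X)\le2-g$. If $h=0$, then $J$ is dominated by a product of curves. If $g=0$ and $h>0$, then $J$ is rational or K3. The remaining case $g=h=1$ is proved in \cite[\S4.8]{GY}.

\emph{Step 2: boundedness.} Let $X$ be of general type. Then $K_X^2\le32\chi(\sO_X)$ in every characteristic \cite{GSZ}. So $1\le\chi(\sO_X)\le2$ and $K_X^2\le64$. The $5$-canonical system embeds the canonical model \cite{Ekedahl}. Hence there is a flat projective family over a scheme $H$ of finite type over $\IZ$ which has all these canonical models among its geometric fibers.

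\emph{Step 3: spreading out.} Let $\Sigma\subset H$ be the set of points of positive characteristic whose geometric fiber is a canonical surface with $p_g=1$ for which (a) or (b) fails. We must show that only finitely many characteristics occur in $\Sigma$.

Suppose not. Then the closure of $\Sigma$ has an irreducible component $B$ which dominates $\Spec\IZ$, and $\Sigma\cap B$ is dense in $B$. Being a canonical surface with $p_g=1$ is a constructible condition, so the generic fiber over $B$ satisfies it. After shrinking $B$, the minimal resolution of the generic fiber spreads out to a simultaneous minimal resolution. Its fibers have constant $K^2$ and $\chi$. Embed the function field of $B$ in $\IC$, and let $X$ now denote the resulting complex surface.

Apply Theorem~\ref{thm:chain} to $X$, and spread out the resulting finite chain of links over a ring $R$ such that $\Spec R$ dominates $B$. If $X$ is accessible, then $\delta_\ell(X_s)=0$ for almost all $s$, by Propositions~\ref{prop:link} and~\ref{prop:moving} and Step~1. If $X$ is not accessible, then $\vol(X)>4\chi(\sO_X)+1$, and the chain ends at some $S_i$ with $K_{S_i}^2\le\vol(X)$. We may assume that $R\supset\sO_F[1/N]$. By Proposition~\ref{prop:link}, we have $\delta_\ell(X_s)=\delta_\ell(S_{i,\mathfrak p})$ for almost all $s$, where $\mathfrak p$ is the prime of $F$ below $s$.

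In either case, after enlarging $R$, both (a) and (b) hold at every point of $\Spec R$ of positive characteristic. The defect is unchanged by finitely generated field extensions, so the image of $\Spec R$ in $B$ is disjoint from $\Sigma$. By Chevalley's theorem, this image contains a dense open subset of $B$. This contradicts the density of $\Sigma\cap B$.
\end{proof}

\end{document}
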